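# Kähler manifolds with an isometry group of cohomogeneity two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study constant scalar curvature Kähler metrics on compact manifolds on which a compact Lie group acts with orbits of codimension two. For a class of such manifolds, we prove that the metric exists if and only if the Futaki integral vanishes and an explicit polynomial is positive. This extends the Podestà–Spiro criterion in cohomogeneity one. We then construct toric manifolds in this class which are K-polystable and carry no such metric. Thus the Yau–Tian–Donaldson conjecture, which holds in cohomogeneity one, fails in cohomogeneity two and fails for toric manifolds.

## 1. Introduction

The cohomogeneity of an action is the codimension of its principal orbits. In [PS1], Podestà and Spiro classified the compact Kähler manifolds with an ordinary cohomogeneity one action and projectable complex structure, which they called *K.O.P. manifolds*. Each of them is encoded by a flag manifold and a segment $\ell_Z$. By [PS1, Thm. 1.3], when the segment represents the first Chern class, a Kähler–Einstein metric exists exactly when a Futaki integral vanishes (see also [KS]).

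The existence problem in cohomogeneity one has since been solved in all classes. After work of Hwang [Hw] and Guan [Gu], Delcroix [D3] proved that a single integral decides whether a polarized manifold of cohomogeneity one has a constant scalar curvature Kähler (cscK) metric. In particular, these manifolds satisfy the Yau–Tian–Donaldson conjecture [Do1]: *$c_1(L)$ contains a cscK metric if and only if $(M,L)$ is K-polystable*.

In higher cohomogeneity, the Kähler–Einstein problem is solved for homogeneous toric bundles [PS2] and for spherical manifolds [D1]. For other polarizations, the criterion of Delcroix and Odaka [D2] involves an infinite dimensional cone of convex functions; for its study in rank two, see [LZ]. Donaldson proved the conjecture for toric surfaces [Do2]. Liu [Li] recently disproved it in general, with a $\mathbb P^1$-bundle over a product of four curves of high genus. To our knowledge, it has remained open for toric and for spherical manifolds.

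This paper has two aims: to extend the criterion of [PS1] to a class of manifolds of cohomogeneity two, and to show that the conjecture fails within that class.

Let $G$ be a compact connected Lie group and let $(M,L)$ be a polarized $G$-manifold which is horospherical of rank two. This means that $G^{\mathbb C}$ has an open orbit which is a $(\mathbb C^*)^2$-bundle over a flag manifold. The segment $\ell_Z$ is now replaced by the moment polygon $\Delta$. For each positive root $\alpha$ not orthogonal to $\Delta$, define on $\Delta$ the function $\ell_\alpha(x)=\langle\alpha,x\rangle/\langle\alpha,2\varpi\rangle$, where $2\varpi$ is the sum of the positive roots. Put
$$P=\prod_\alpha\ell_\alpha,\qquad S=\sum_\alpha\frac1{\ell_\alpha}.$$
We call $(M,L)$ *rectangular* if, after multiplying $L$ by a positive rational number:

- i) $\Delta=\{x_0+te_1+(y/\lambda)e_2 : (t,y)\in Q\}$, where $Q=[-1,1]^2$, $\lambda>0$ is rational and $e_1,e_2$ is a basis of the weight lattice of $M$;
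- ii) each $\ell_\alpha$ is either positive on $Q$ or a multiple of $1+t$ or $1-t$;
- iii) $P$ and $S$ are even in $y$.

For a continuous function $f$ on $Q$, write $\bar f(t)=\frac12\int_{-1}^1f\,dy$ and
$$\mathcal L(f)=\int_{t=\pm1}fP\,dy+\lambda\int_{y=\pm1}fP\,dt+\iint_Q f\,(S-c)P\,dt\,dy,\tag{1.1}$$
where the constant $c$ is fixed by $\mathcal L(1)=0$. We associate with $(M,L)$ a polynomial $F$ on $[-1,1]$ and a rational function $\Psi$ on $Q$:
$$F(s)=\tfrac12\mathcal L\big((s-t)_+\big),\qquad \Psi=S-c-\frac1P\,\frac{\partial^2}{\partial t^2}\Big(\frac{FP}{\bar P}\Big).\tag{1.2}$$
The number $F(1)$ is the Futaki integral. We call $(M,L)$ *thin* if $\sup\Psi<0$ on the interior of $Q$. Our first main theorem is the following.

**Theorem 1.1.** *Let $(M,L)$ be rectangular and thin. Then:*

1. *$c_1(L)$ contains a cscK metric if and only if $F(1)=0$ and $F>0$ on $(-1,1)$;*
2. *$(M,L)$ is $G^{\mathbb C}$-equivariantly K-polystable if and only if $F(1)=0$ and $F>0$ at the rational points of $(-1,1)$.*

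In cohomogeneity one the positivity of $F$ is automatic (Remark 1.3). The second main theorem shows that in cohomogeneity two it can fail at irrational points only, and that no test configuration, equivariant or not, detects the failure.

**Theorem 1.2.** *For every sufficiently large integer $k$ there is a smooth polarized toric manifold $(M,L)$ of dimension $4k^5+6$ with the following properties:*

1. *$M$ is a $\mathbb P^1\times\mathbb P^1$-bundle over a product of projective spaces, and a compact semisimple group acts on it with cohomogeneity two;*
2. *$(M,L)$ is K-polystable: every normal ample test configuration has Donaldson–Futaki invariant $\mathrm{DF}\ge0$, with equality only for product configurations;*
3. *$c_1(L)$ contains no cscK metric and no extremal metric.*

By [D3], the cohomogeneity in Theorem 1.2 is the least possible.

**Remark 1.3.** Let $M_1$ be any polarized K.O.P. manifold. Then $M=M_1\times\mathbb P^1$ is rectangular and $\Psi=-\lambda$, so $M$ is thin. By (2.1) below, $F''/P$ is convex, so $F''$ is negative on at most one interval. The boundary conditions in (2.1) then give $F>0$ on $(-1,1)$ whenever $F(1)=0$; this is the argument of [Hw], [Gu]. Hence Theorem 1.1 contains the existence criterion of [PS1, Thm. 1.3].

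**Remark 1.4.** The idea of a polynomial with an irrational double root is due to Apostolov, Calderbank, Gauduchon and Tønnesen-Friedman [ACGT]. Their examples, and Liu's, obtain it from curves of negative curvature in the base, which a toric manifold cannot supply. Here the boundary term $\lambda P(t,1)$ plays that role. The degeneration of a filtration by a torus, used in §4, comes from [CS]. Liu also compares two opposite initial filtrations and proves that they are affine. Our way of concluding, by reflections of the polytope and a double cover, is different.

**Remark 1.5.** We do not know an explicit criterion for all manifolds of cohomogeneity two, nor the least dimension of a toric counterexample. Theorem 1.2 does not conflict with the uniform version of the conjecture ([D2], [Tr]).

## 2. Rectangular manifolds: proof of Theorem 1.1

### 2.1 The stability functional

Up to a positive factor, (1.1) is the functional of [D2], written for convex functions. The valuation cone of a horospherical manifold is the whole plane. Put
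$$\|f\|=\inf_{l\ \mathrm{linear}}\iint_Q\big(f+l-\min(f+l)\big)P .$$
The result we need then reads as follows.

**Theorem 2.1** ([D2, Thm. 1.1, and the Appendix by Odaka]). *Let $f$ range over the rational piecewise linear convex functions on $Q$.*

- *a) $(M,L)$ is equivariantly K-polystable if and only if $\mathcal L(f)\geq0$ for all $f$, with equality only for affine $f$.*
- *b) $c_1(L)$ contains a cscK metric if and only if there is $\varepsilon>0$ such that $\mathcal L(f)\ge\varepsilon\|f\|$ for all $f$.*

Differentiating (1.2) and using $\mathcal L(1)=0$, we get
$$F''=\lambda P(t,1)+\overline{(S-c)P},\qquad F(-1)=0,\qquad F'(\pm1)=\mp\bar P(\pm1).\tag{2.1}$$
Moreover, $\mathcal L(y)=0$ and $\mathcal L(t)=-2F(1)$. So $\mathcal L$ vanishes on affine functions if and only if $F(1)=0$.

By ii), $P$ is the product of a positive function on $Q$ and of $p(t)=(1+t)^{m_1-1}(1-t)^{m_2-1}$, for some $m_1,m_2\ge1$. In particular, $\rho=P/\bar P$ is smooth and positive on $Q$.

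### 2.2 An integral formula

The next lemma is a weighted form of Donaldson's integration by parts [Do1].

**Lemma 2.2.** *Let $(M,L)$ be rectangular and thin, with $F(1)=0$. Put $A_1=F\rho$ and define $A_2$ by $\partial_y^2A_2=\Psi P$ and $A_2(t,\pm1)=0$. Then, for smooth $f$,*
$$\mathcal L(f)=\iint_Q(A_1f_{tt}+A_2f_{yy}).\tag{2.2}$$
*Furthermore, $A_2\ge\delta(1-y^2)p$ for some $\delta>0$. If $F>0$ on $(-1,1)$, then also $A_1\ge\delta(1-t^2)p$ for some $\delta>0$.*

*Proof.* By definition, $\partial_t^2A_1+\partial_y^2A_2=(S-c)P$. On $t=\pm1$ we have $A_1=0$ and $\partial_tA_1=\mp P$. Since $\bar\rho=1$, (2.1) gives $\overline{\Psi P}=-\lambda P(t,1)$. As $A_2$ is even in $y$, it follows that $\partial_yA_2=\mp\lambda P$ on $y=\pm1$. Two integrations by parts give (2.2).

Thinness says that $-\partial_y^2A_2$ is at least a positive multiple of $p(t)$, which gives the bound on $A_2$. For $A_1$, it suffices to see that $F$ vanishes at $1$ to order exactly $m_2$, and at $-1$ to order exactly $m_1$. If $m_2=1$, then $F'(1)<0$. If $m_2>1$, then $F(1)=F'(1)=0$, while the term $\overline{SP}$ makes $F''$ vanish to order exactly $m_2-2$. The other endpoint is treated in the same way. ∎

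Every continuous convex function on $Q$ is a uniform limit of smooth convex ones. We use this in the next proposition and in §2.3.

**Proposition 2.3.** *In the situation of Lemma 2.2, suppose that $F\geq0$. Then $\mathcal L(f)\ge0$ for every continuous convex $f$. If equality holds, $f$ is affine on each strip between two consecutive zeros of $F$.*

*Proof.* By approximation, $\mathcal L(f)$ is at least the integral, over the interior of $Q$, of $A_1$ and $A_2$ against the nonnegative measures $f_{tt}$ and $f_{yy}$. If $\mathcal L(f)=0$, both measures vanish where $F>0$. The Hessian of $f$ is semidefinite, so it vanishes there too. ∎

**Lemma 2.4.** *There is a constant $C$ such that every smooth convex $f$ satisfies*
$$\|f\|\le C\,\mathcal E(f),\qquad \mathcal E(f)=\iint_Q\big((1-t^2)f_{tt}+(1-y^2)f_{yy}\big)p .$$

*Proof.* Let $Q'=[-\frac12,\frac12]^2$. Since $2|f_{ty}|\le f_{tt}+f_{yy}$, the Poincaré inequality allows us to subtract an affine function so that $\iint_{Q'}|f|\le C\mathcal E(f)$.

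For a convex function $u$ on $[-1,1]$, the numbers $|u(0)|$ and $|u'(0)|$ are bounded by $C\int_{-1/2}^{1/2}|u|$. Taylor's formula at $0$ then gives, for $q=1$ or $q=p$,
$$\int_{-1}^1|u|\,q\le C\int_{-1/2}^{1/2}|u|+C\int_{-1}^1(1-s^2)\,q\,u''.$$
Apply this first in $y$, for $|t|\le\frac12$, and then in $t$. We obtain $\iint_Q|f|p\le C\mathcal E(f)$. Finally, averaging $f(x)\ge2f(\frac{x+z}2)-f(z)$ over $z\in Q'$ gives $-\min f\le C\mathcal E(f)$. ∎

### 2.3 Proof of Theorem 1.1

Either condition in Theorem 2.1 forces $\mathcal L$ to vanish on affine functions. So we may assume that $F(1)=0$.

If a cscK metric exists, then $2F(s)\ge\varepsilon\|(s-t)_+\|$ for rational $s$, hence for all $s$ by continuity. Thus $F>0$ on $(-1,1)$. Conversely, if $F>0$, Lemmas 2.2 and 2.4 give $\mathcal L(f)\ge\varepsilon\|f\|$. This proves (1).

Equivariant K-polystability gives $F(s)>0$ for rational $s\in(-1,1)$. Conversely, that condition implies $F\ge0$, so Proposition 2.3 applies. A rational piecewise linear function cannot have a corner along $t=s$ with $s$ irrational. Hence $\mathcal L(f)=0$ forces $f$ to be affine. This proves (2). ∎

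## 3. Toric models with an irrational double root

### 3.1 The models

Choose integers $d_j\ge1$, $p_j$, $q_j$ and rational numbers $c_j$ and $\lambda>0$, such that the functions
$$h_j=c_j+p_jt+q_jy/\lambda$$
are positive on $Q$. On $B=\prod_j\mathbb P^{d_j}$, let $L_1=\boxtimes_j\mathcal O(p_j)$ and $L_2=\boxtimes_j\mathcal O(q_j)$, and put
$$M=\mathbb P(\mathcal O\oplus L_1)\times_B\mathbb P(\mathcal O\oplus L_2).$$
This is a smooth toric manifold. We polarize it, up to a multiple, by the Delzant polytope
$$\Pi=\{(t,Y,(z_j)) : (t,y)\in Q,\ z_j\in h_j(t,y)\,\Sigma_j\},\qquad Y=y/\lambda,$$
where $\Sigma_j$ is the standard $d_j$-simplex. The manifold $M$ is horospherical of rank two for $\prod SU(d_j+1)\times T^2$. Its invariants are
$$P=\mathrm{const}\cdot\prod_jh_j^{d_j},\qquad S=\sum_j\frac{d_j(d_j+1)}{h_j}.$$
If $L_1$ and $L_2$ are linearly independent in $\operatorname{Pic}B$, the semisimple group $\prod SU(d_j+1)$ already acts with cohomogeneity two.

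Fix a large integer $k$ and put $D=k^5$, $\kappa_1=k^3$, $\kappa_2=2k^3$. We take the following factors for $B$:

- four copies of $\mathbb P^1$, with $h=N(2\pm t\pm y/k)$, where $N$ is a positive integer;
- for $i=1,2$ and for each sign, factors $\mathbb P^{d_{ij}}$ with $h=n_{ij}(\kappa_i\pm t)$, where the $n_{ij}$ are positive integers and $\sum_jd_{ij}=D$.

The numbers $d_{ij}$ and $n_{ij}$ are the same for the two signs. The only remaining integrality requirement is $N\lambda/k\in\mathbb Z$. The resulting manifold has dimension $4D+6$, is rectangular, and satisfies (1) of Theorem 1.2.

Put
$$\sigma_i=\sum_j\frac{d_{ij}(d_{ij}+1)}{n_{ij}},\qquad W=\prod_{i=1}^2\Big(1-\frac{t^2}{\kappa_i^2}\Big)^D,\qquad \varphi_i=\frac{t^2}{1-t^2/\kappa_i^2}.$$
We normalize $P$ as
$$P=W\cdot\Big((4-t^2)^2-\frac{2y^2}{k^2}(4+t^2)+\frac{y^4}{k^4}\Big).$$
Introduce the parameters
$$b_i=\frac{2\sigma_i}{\kappa_i^3},\qquad \nu=\frac{4\lambda}{3k^2},\qquad e=c-\lambda-\frac{2\sigma_1}{\kappa_1}-\frac{2\sigma_2}{\kappa_2}.$$
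Then
$$S-c=-\lambda-e+b_1\varphi_1+b_2\varphi_2+\frac2N\sum_{\pm,\pm}\frac1{2\pm t\pm y/k},\tag{3.1}$$
and (2.1) becomes $F''=g$, where
$$g=\bar P\,(b_1\varphi_1+b_2\varphi_2-e)-\nu W\Big(4+t^2-\frac3{5k^2}\Big)+\frac{16}NW\Big(4-t^2-\frac1{3k^2}\Big).\tag{3.2}$$
Since $D/\kappa_i^2\le1/k$, as $k\to\infty$ we have $W\to1$, $\varphi_i\to t^2$, $\rho\to1$ and $P\to(4-t^2)^2$, all in $C^2$.

### 3.2 Two lemmas

The first lemma lets us vary $\sigma_i$ without changing $P$. It rests on Vose's theorem [Vo]: *every fraction in $(0,1)$ with denominator $b$ is a sum of $O(\sqrt{\log b})$ unit fractions.*

**Lemma 3.1.** *Given $C>0$, the following holds for all large $D$. Every rational $\sigma\in[1,D^2/16]$ with denominator at most $D^{CD}$ can be written as $\sum_jd_j(d_j+1)/n_j$, with positive integers $d_j,n_j$ and $\sum_jd_j=D$.*

*Proof.* Let $d\ge0$ be the largest integer with $d(d+1)<\sigma$, so that $d\le D/4$. Write $\sigma=d(d+1)+2i+2x$, with $i\in\{0,\dots,d\}$ and $x\in(0,1]$. By Vose's theorem, $2x$ is a sum of $O(\sqrt{D\log D})$ terms of the form $2/n$. This gives a representation with $\sum d_j\le D/2+O(\sqrt{D\log D})\le D$. Replacing a term $\frac2n$ by $\frac2{2n}+\frac2{2n}$ increases $\sum d_j$ by one, so we can reach $D$ exactly. ∎

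Let $t_0=1/\sqrt2$. For an even polynomial $u$, put $U(t)=\int_0^t(t-s)u(s)\,ds$ and
$$I(u)=\big(U'(1),\ t_0U'(t_0),\ U(1)-U(t_0)\big).$$
The map $I$ is linear, and
$$I(t^{2j})=\frac1{2j+1}\Big(1,\ 2^{-j-1},\ \frac{1-2^{-j-1}}{2j+2}\Big)\in\mathbb Q^3.\tag{3.3}$$
We want to solve
$$I(g)=(-\bar P(1),0,0).\tag{3.4}$$
This says that the even polynomial $F$ with $F''=g$ and $F(1)=0$ satisfies the boundary conditions in (2.1) and has multiple roots at $\pm t_0$.

**Lemma 3.2.** *The map $I$ is injective on each of the three dimensional spaces*
$$\langle\bar P,\ \bar P\varphi_1,\ \bar P\varphi_2\rangle\qquad\text{and}\qquad\langle(4-t^2)^2,\ t^2(4-t^2)^2,\ 4+t^2\rangle.$$

*Proof.* If $I(u)=0$, then $U'$ vanishes at $0$, $t_0$ and $1$, and also at a point between $t_0$ and $1$. So $u$ has three distinct zeros in $(0,1)$.

A nonzero element of the first space is a positive function times a polynomial of degree at most two in $v=t^2$. It therefore has at most two such zeros. The same bound holds in the second space, because $(4+v)/(4-v)^2$ is strictly convex on $[0,1]$. ∎

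### 3.3 Choice of the parameters

**Proposition 3.3.** *For large $k$, the parameters can be chosen so that $N\lambda/k$ is an even integer, $(M,L)$ is thin, $F(1)=0$, and $F\ge0$ on $[-1,1]$ with $\pm t_0$ as its only interior zeros.*

*Proof. The limit problem.* Let $\theta=9/55036$ and
$$F_\infty=\theta\,(1-t^2)(2t^2-1)^2(30201-2683\,t^2).$$
Expanding, one finds $F_\infty'(1)=-9$ and
$$F_\infty''=\theta\big[(4-t^2)^2(600992\,t^2+539896)-2236428\,(4+t^2)\big].$$
Now let $N\ge k$ and $\sigma_2\in[1,2]$, so that $1/N$ and $b_2$ tend to $0$. Regard (3.4) as a linear system in $(e,b_1,\nu)$. By Lemma 3.2, its matrix converges to an invertible one. For large $k$ it therefore has a unique solution, and uniformly in $N$ and $\sigma_2$,
$$(e,b_1,\nu)\to(e_\infty,b_\infty,\nu_\infty)=\theta\,(-539896,\ 600992,\ 2236428).$$
Note that $b_\infty>0$ and $\nu_\infty>0$.

*Integrality.* The solution has the form
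$$\nu=\nu_0+\nu_1b_2+\nu_2/N,$$
with rational $\nu_i$ depending only on $k$. We have $\nu_1\ne0$. Otherwise $I(\bar P\varphi_2)$ would lie in the span of $I(\bar P)$ and $I(\bar P\varphi_1)$, contradicting Lemma 3.2.

Put $N=k+\lceil4\kappa_2^3/|\nu_1|\rceil$. As $\sigma_2$ runs through $[1,2]$, the number $N\nu$ covers an interval of length at least $8$. Choose $\sigma_2$ so that $N\nu\in8\mathbb Z$. Then $\sigma_2$ is rational, $\lambda=3k^2\nu/4$ is positive and rational, and $N\lambda/k$ is an even integer.

*Realization of $\sigma_1$ and $\sigma_2$.* The polynomials occurring in (3.2) have degree at most $4D+6$. Their coefficients are bounded and have the common denominator $15k^4(\kappa_1\kappa_2)^{2D}$. By (3.3), the coefficients of the linear system have numerators and denominators at most $D^{O(D)}$.

This bound is preserved by a bounded number of arithmetic operations. So it holds successively for the $\nu_i$, for $N$, for the integer $N\nu=O(N)$, for $\sigma_2$, and for $\sigma_1=b_1k^9/2$. Since $D^2=k^{10}$, both $\sigma_i$ lie in $[1,D^2/16]$ for large $k$. Lemma 3.1 now provides the $d_{ij}$ and $n_{ij}$. By (3.4), the constant $c$ corresponding to $e$ is the one for which $\mathcal L(1)=0$.

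*Signs.* We have $F\to F_\infty$ in $C^2$. The polynomial $F_\infty$ has simple zeros at $\pm1$, nondegenerate minima at $\pm t_0$, and is positive elsewhere on $[-1,1]$. Since $F(\pm1)=F(\pm t_0)=F'(\pm t_0)=0$ exactly, $F$ has the same properties for large $k$. Finally, (3.1) gives $\Psi=-\lambda+O(1)$, and $\lambda\to\infty$. So $(M,L)$ is thin. ∎

Let $M_\pm\subset M$ be the divisors corresponding to the facets $\Pi_\pm=\{y=\pm1\}$. All the $q_j$ are even, so we can form the model $M'$ with data $q_j/2$ and $\lambda/2$. It has the same functions $h_j$ as $M$. Squaring the fibre coordinate of the second $\mathbb P^1$ gives a double cover $\pi:M'\to M$, branched along $M_+\cup M_-$, and the polarization of $M'$ is $\pi^*L$.

**Lemma 3.4.** *For large $k$, the class $c_1(\pi^*L)$ contains a cscK metric.*

*Proof.* The polynomial $F^*$ of $M'$ is even, so $F^*(1)=0$. Its second derivative is given by (3.2), with $\nu/2$ in place of $\nu$ and with $e$ readjusted by (2.1). Hence $F^*\to\frac12(F_\infty+F_0)$ in $C^2$, where, for some constant $e_0$,
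$$F_0''=(4-t^2)^2(b_\infty t^2-e_0),\qquad F_0(\pm1)=0,\qquad F_0'(\pm1)=\mp9.$$
Since $b_\infty>0$, the function $F_0''$ is negative on a single interval. So $F_0>0$ on $(-1,1)$, and therefore $F^*>0$ there for large $k$. The function $\Psi$ of $M'$ is $-\lambda/2+O(1)$, so Theorem 1.1 applies. ∎

## 4. The initial filtrations of a test configuration

From now on $(M,L)$ is as in Proposition 3.3, with $k$ large, and $n=\dim M$. We may replace $L$ by any multiple, and we assume that $\Pi$ is a lattice polytope. We continue to write $t$ and $y$ for the corresponding affine functions on $\Pi$.

### 4.1 The toric functional

Let $d\sigma$ be the lattice measure on $\partial\Pi$. Donaldson's functional is
$$\hat{\mathcal L}(f)=\int_{\partial\Pi}f\,d\sigma-\hat c\int_\Pi f\,dx,$$
where $\hat c$ is fixed by $\hat{\mathcal L}(1)=0$. The hyperplanes $t=\pm t_0$ cut $\Pi$ into three *slabs*.

**Proposition 4.1.** *If $f$ is continuous and convex on $\Pi$, then $\hat{\mathcal L}(f)\geq0$. If equality holds, $f$ is affine on each slab.*

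*Proof.* We compute in the normalization of §3. Write $z_j=h_jw_j$ with $w_j\in\Sigma_j$, and let $f_w(t,y)$ denote $f$ in these coordinates. Each $f_w$ is convex, because the $h_j$ are affine. Let $\tilde f$ be the mean of $f_w$ over $w$.

Let $\Lambda_j(t,y)$ be the mean of $f_w(t,y)$ over $\{w_j\in\partial\Sigma_j\}$, minus $\tilde f(t,y)$. We have $\sigma(\partial\Sigma_j)/\operatorname{vol}\Sigma_j=d_j(d_j+1)$. The change of variables therefore shows that $\hat{\mathcal L}(f)$ is a positive multiple of
$$\mathcal L(\tilde f)+\sum_j\iint_Q\frac{d_j(d_j+1)}{h_j}\,\Lambda_j\,P .$$

The mean of a convex function over the boundary of a simplex is at least its mean over the simplex, with equality only for affine functions. This follows by coning from the barycentre. Together with Proposition 2.3, it gives $\hat{\mathcal L}(f)\ge0$.

Suppose that equality holds. Then $f$ is affine in each $z_j$ separately. Also $\tilde f$, and hence every $f_w$, is affine on the three strips of $Q$. So each interior point of a slab is interior to $n$ segments, with independent directions, on which $f$ is affine. A supporting affine function at that point agrees with $f$ on these segments, hence on their convex hull. Thus $f$ is locally affine inside each slab. ∎

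We also need a one-sided Euler–Maclaurin formula.

**Lemma 4.2.** *If $\Gamma$ is continuous and concave on $\Pi$, then*
$$\sum_{u\in m\Pi\cap\mathbb Z^n}\Gamma(u/m)\le m^n\int_\Pi\Gamma+\frac{m^{n-1}}2\int_{\partial\Pi}\Gamma\,d\sigma+o(m^{n-1}).$$

*Proof.* Fix a $\mathbb Z^n$-periodic triangulation of $\mathbb R^n$ with vertex set $\mathbb Z^n$. For $\phi\in C(\Pi)$, define $\phi_m$ on $m\Pi$ as follows. On the simplices contained in $m\Pi$, it is the linear interpolation of $\phi(\cdot/m)$; elsewhere it equals $\phi(\cdot/m)$. Put
$$\mu_m(\phi)=\int_{m\Pi}\phi_m-\sum_u\phi(u/m).$$
Each hat function of the triangulation has integral $1$. So only a layer of bounded depth along $\partial(m\Pi)$ contributes to $\mu_m$, and $|\mu_m(\phi)|\le Cm^{n-1}\sup|\phi|$.

For polynomial $\phi$, interpolation changes the integral by $O(m^{n-2})$. The usual Euler–Maclaurin formula (see [D2, §3.2]) then gives $m^{1-n}\mu_m(\phi)\to-\frac12\int_{\partial\Pi}\phi\,d\sigma$. By density, this holds for all continuous $\phi$. For concave $\Gamma$ we have $\Gamma_m\le\Gamma(\cdot/m)$, and the lemma follows. ∎

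### 4.2 Monomial orders

Let $(\mathcal M,\mathcal H)$ be a normal ample test configuration, which we may assume has exponent one. We follow the conventions of [BHJ]. The configuration defines a decreasing, multiplicative, linearly bounded $\mathbb Z$-filtration $\mathcal F$ of $R=\bigoplus_mR_m$, where $R_m=H^0(M,mL)$. If $\mathrm w_m$ is the sum of its jumps on $R_m$, then
$$\frac{\mathrm w_m}{m\dim R_m}=\mathrm E(\mathcal M)-\frac{\mathrm{DF}(\mathcal M)}{2m}+O(m^{-2}).\tag{4.1}$$

The space $R_m$ has a basis of monomials indexed by $m\Pi\cap\mathbb Z^n$. A *monomial order* is a translation invariant total order $\prec$ on $\mathbb Z^n$. Given one, put
$$g_m(u)=\max\{a : \text{some } s\in\mathcal F^aR_m\text{ has largest exponent }u\}\in\mathbb Z.$$
The values of $g_m$ are the jumps of $\mathcal F$ on $R_m$, counted with multiplicity. Also $g_{m+m'}(u+u')\ge g_m(u)+g_{m'}(u')$. So the $g_m$ define a torus invariant filtration, the *initial filtration*.

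Let $\Gamma=\Gamma^\prec$ be its concave transform ([BC], [WN]). At rational interior points it is given by $\Gamma(x)=\lim g_m(mx)/m$. It is bounded and concave, so it extends continuously to the polytope $\Pi$. We have $g_m(u)\le m\Gamma(u/m)$ for all $u$, and by [BC, Thm. 1.11] the total defect satisfies
$$\delta_m:=\sum_u\big(m\Gamma(u/m)-g_m(u)\big)=o(m^{n+1}).$$
In particular, the mean of $\Gamma$ on $\Pi$ equals $\mathrm E(\mathcal M)$, for every order.

**Proposition 4.3.** *We have $\mathrm{DF}(\mathcal M)\geq0$. If $\mathrm{DF}(\mathcal M)=0$, then every $\Gamma^\prec$ is an affine function with integer coefficients.*

*Proof.* Insert Lemma 4.2 into $\mathrm w_m=m\sum_u\Gamma(u/m)-\delta_m$ and compare with (4.1). This gives
$$\operatorname{vol}(\Pi)\,\mathrm{DF}(\mathcal M)\ge\hat{\mathcal L}(-\Gamma)+2\limsup_m\frac{\delta_m}{m^n}.$$
Both terms on the right are nonnegative, so $\mathrm{DF}(\mathcal M)\ge0$.

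If $\mathrm{DF}(\mathcal M)=0$, then $\delta_m=o(m^n)$, and on each slab $\Gamma=\langle\xi,x\rangle+\xi_0$ for some $\xi,\xi_0$. The $g_m(u)$ are integers. Hence the distance from $\langle\xi,u\rangle+m\xi_0$ to $\mathbb Z$ tends to zero on average over the lattice points of the dilated slab.

Comparing neighbouring lattice points gives $\xi\in\mathbb Z^n$. Comparing $m$ with $m+1$ then gives $\xi_0\in\mathbb Z$. Two different integral affine functions cannot agree on the irrational hyperplane $t=t_0$ or $t=-t_0$. So the three affine pieces coincide. ∎

For an affine function $\Gamma$, let $\beta(\Gamma)$ be its mean on $\Pi_+$ minus its mean on $\Pi$. The fibre mean $\tilde\Gamma$ is affine in $(t,y)$, and $P$ is even in both variables. Hence the mean of $\Gamma$ on $\Pi_-$ minus its mean on $\Pi$ equals $-\beta(\Gamma)$.

**Lemma 4.4.** *Every affine reflection $\varrho$ which preserves $\Pi$ fixes $t$ and $y$. In particular, $\beta(\Gamma\circ\varrho)=\beta(\Gamma)$.*

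*Proof.* Write $\varrho(x)=x-\phi(x)r$, with $\phi$ affine and $r$ a vector. All the $p_j$ are nonzero, so the only pairs of parallel facets are $t=\pm1$ and $y=\pm1$. Hence $\varrho$ descends to an affine map $\bar\varrho$ of $Q$.

Suppose that $r$ has a nonzero projection to the $(t,y)$-plane. Then $\phi$ depends only on $(t,y)$, so $\varrho$ carries each fibre $\prod h_j\Sigma_j$ to another fibre by a translation. This forces $h_j\circ\bar\varrho=h_j$ for all $j$. The $h_j$ separate the points of $Q$, so $\bar\varrho$ is the identity and $\phi=0$, a contradiction. ∎

**Proposition 4.5.** *If $\mathrm{DF}(\mathcal M)=0$, then $\beta(\Gamma^\prec)$ does not depend on the order $\prec$.*

*Proof.* The monomial orders form a compact space, in which convergence means eventual agreement on each finite set. The functions $\Gamma^\prec$ are integral and uniformly bounded, so there are only finitely many of them.

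*The map $\prec\ \mapsto\Gamma^\prec$ is locally constant.* Suppose that $\prec_i$ converges to $\prec$ and that $\Gamma^{\prec_i}=\Gamma'$ for all $i$. For fixed $m$, the function $g_m$ is the same for $\prec_i$ and $\prec$ when $i$ is large. So $g_m(u)\le m\Gamma'(u/m)$, and hence $\Gamma^\prec\le\Gamma'$. The two functions have the same mean, so they are equal.

*Crossing a wall.* Let $\eta$ be a linear form with $\ker\eta\cap\mathbb Z^n=\mathbb Zr$, $r\ne0$. Exactly two orders refine $\eta$; call their transforms $\Gamma_1$ and $\Gamma_2$. Consider a line $u+\mathbb Zr$. For either order, the number of its points with $g_m\ge a$ is the dimension of the space of $\eta$-leading forms of elements of $\mathcal F^aR_m$ supported on that line. So the two functions $g_m$ take the same values on the line, with multiplicities.

Letting $m\to\infty$, we find that $\Gamma_1$ and $\Gamma_2$ have the same distribution on almost every chord of $\Pi$ parallel to $r$. By continuity this holds on every such chord. Since both functions are affine, either $\Gamma_1=\Gamma_2$, or $\partial_r\Gamma_2=-\partial_r\Gamma_1\neq0$ and they agree at the midpoint of each chord. In the second case
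$$\varrho(x)=x-\frac{\Gamma_1(x)-\Gamma_2(x)}{\partial_r\Gamma_1}\,r$$
is an affine reflection which reverses each chord, and $\Gamma_2=\Gamma_1\circ\varrho$. By Lemma 4.4, $\beta(\Gamma_1)=\beta(\Gamma_2)$.

*Conclusion.* Let $\Omega$ be the set of linear forms whose kernel meets $\mathbb Z^n$ in rank at most one. It is the complement of countably many subspaces of codimension two, hence connected. By the previous step, $\beta$ defines a function on $\Omega$.

If $\eta_i\to\eta$, every limit of orders refining the $\eta_i$ refines $\eta$. So this function is locally constant, and therefore constant. Finally, on any finite set, every monomial order agrees with the order defined by some generic linear form. By local constancy, $\beta$ has the same value for all orders. ∎

## 5. K-polystability: proof of Theorem 1.2

We recall the following facts on the non-Archimedean Mabuchi functional from [BHJ, §7]. On the compactification of $\mathcal M$ over $\mathbb P^1$, put $K^{\log}=K_{\mathcal M/\mathbb P^1}+\mathcal M_{0,\mathrm{red}}-\mathcal M_0$. Then
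$$\mathrm M^{\mathrm{NA}}(\mathcal M)=\frac{(K^{\log}\cdot\mathcal H^n)-n\,(K_M\cdot L^{n-1})\,\mathrm E(\mathcal M)}{(L^n)},\qquad \mathrm E(\mathcal M)=\frac{(\mathcal H^{n+1})}{(n+1)(L^n)}.\tag{5.1}$$
One has $\mathrm M^{\mathrm{NA}}\le\mathrm{DF}$, with equality exactly when the central fibre is reduced. A normalized base change of degree $d$ multiplies $\mathrm M^{\mathrm{NA}}$ by $d$, and for suitable $d$ it makes the central fibre reduced. We also use the theorem of [BDL]: *a polarized manifold with a cscK metric is K-polystable.*

*Proof of Theorem 1.2.* Property (1) was noted in §3.1.

Since $F(t_0)=0$, Theorem 1.1 shows that $c_1(L)$ contains no cscK metric. By Proposition 4.1, $\hat{\mathcal L}$ vanishes on affine functions. So the Futaki invariant vanishes on a maximal torus, and an extremal metric would be cscK. This proves (3).

For (2), Proposition 4.3 gives $\mathrm{DF}\geq0$ for all normal ample test configurations. By base change, $\mathrm M^{\mathrm{NA}}\ge0$ as well. Suppose that $\mathrm{DF}(\mathcal M)=0$. Then $\mathrm M^{\mathrm{NA}}(\mathcal M)=0$ and $\mathcal M_0$ is reduced. We must show that $\mathcal M$ is a product.

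Let $\mathcal M_\pm$ be the closure of $M_\pm\times\mathbb C^*$ in $\mathcal M$. It is a test configuration for $M_\pm$, and in large degree its filtration is the image of $\mathcal F$. Choose a monomial order refining $\pm y$, with transform $\Gamma_\pm$. For this order, a section has nonzero restriction to $M_\pm$ exactly when its largest exponent lies in $m\Pi_\pm$.

The jumps of the image filtration are therefore the numbers $g_m(u)\le m\Gamma_\pm(u/m)$ with $u\in m\Pi_\pm$. So $\mathrm E(\mathcal M_\pm)$ is at most the mean of $\Gamma_\pm$ on $\Pi_\pm$. By Proposition 4.5,
$$\mathrm E(\mathcal M_+)+\mathrm E(\mathcal M_-)-2\mathrm E(\mathcal M)\le\beta(\Gamma_+)-\beta(\Gamma_-)=0.\tag{5.2}$$

Let $\mathcal M'$ be the normalization of $\mathcal M$ in the function field of $M'\times\mathbb C$. With the pullback of $\mathcal H$, it is a normal ample test configuration for $(M',\pi^*L)$. By the Hurwitz formula, its divisor $K^{\log}$ is the pullback of $K^{\log}+\frac12(\mathcal M_++\mathcal M_-)$, and $K_{M'}=\pi^*(K_M+\frac12(M_++M_-))$. Since $P$ is even in $y$, we have $(M_+\cdot L^{n-1})=(M_-\cdot L^{n-1})$. Hence (5.1) and (5.2) give
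$$\mathrm M^{\mathrm{NA}}(\mathcal M')=\mathrm M^{\mathrm{NA}}(\mathcal M)+\frac{n\,(M_+\cdot L^{n-1})}{2\,(L^n)}\Big(\mathrm E(\mathcal M_+)+\mathrm E(\mathcal M_-)-2\mathrm E(\mathcal M)\Big)\le0 .$$
So some normalized base change $\mathcal M'_d$ has $\mathrm{DF}\le0$. By Lemma 3.4 and [BDL], it is the product configuration of a one-parameter subgroup $\chi$ of $\operatorname{Aut}(M',\pi^*L)$.

The covering involution $\iota$ extends to $\mathcal M'_d$. It therefore belongs to the group $Z_\chi\ltimes U_\chi$ of automorphisms preserving the filtration of $\chi$, where $Z_\chi$ is the centralizer of $\chi$ and $U_\chi$ is unipotent. An element of finite order in this group is $U_\chi$-conjugate to an element of $Z_\chi$. Conjugating $\chi$ by $U_\chi$ does not change its filtration, so we may assume that $\chi$ commutes with $\iota$.

Then $\chi$ descends to $(M,L)$, and $\mathcal M_d=\mathcal M'_d/\iota$ is the corresponding product configuration. Since $\mathcal M_0$ is reduced, the ordinary base change of $\mathcal M$ is already normal and equals $\mathcal M_d$. So the filtration of $\mathcal M_d$ is $\mathcal F$ with its jumps multiplied by $d$.

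All the weights of $\chi$ on $R$ are thus divisible by $d$. Hence $\chi=\chi_0^d$ for a one-parameter subgroup $\chi_0$, and $\mathcal M$ is the product configuration of $\chi_0$. ∎
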